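\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\hdim}{\dim_{\mathrm H}}

\begin{document}
\title[Arbitrary fractals under continuum many bases]{Equidistribution and shrinking targets on an arbitrary fractal under continuum many bases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11K06, 11J83; Secondary 11B30, 28A80, 42A38}
\keywords{Uniform distribution, Shrinking target, Frostman measure, Exceptional set, Sum-product phenomenon}

\begin{abstract}
We study the distribution of the sequence $x\beta^n$ modulo one when $x$ is confined to a fractal and the base $\beta$ varies. Let $\mu$ be a finite measure which vanishes on sets of Hausdorff dimension zero. No self-similarity, invariance, regularity or Fourier decay is assumed. We prove that for all $\beta>1$ outside a set of Hausdorff dimension zero, the sequence is uniformly distributed for $\mu$-almost every $x$, with a power saving in the discrepancy, and the divergent part of Khintchine's theorem holds for $\mu$ with arbitrary moving targets. For an $s$-Frostman measure the convergent part holds outside a set of bases of dimension at most $1-s$, and this bound is sharp. The main tool is an Erd\H{o}s--Kahane theorem for all Frostman measures: the product $\widehat\mu(\beta\xi)\cdots\widehat\mu(\beta^J\xi)$ decays polynomially for all $\beta$ outside a set whose dimension tends to zero as $J\to\infty$.
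\end{abstract}

\maketitle

\section{Introduction}

How a real number behaves when it is read in different bases is one of the oldest questions of metric number theory (see Bugeaud's book \cite{Bu}). A real base $\beta>1$ acts on a point $x$ in two classical ways, which agree when $\beta$ is an integer. The first is the beta-transformation $T_\beta x=\beta x\bmod 1$. Schmeling \cite{Sc} showed that the orbit of a given $x\in(0,1]$ is dense for almost every $\beta$, and L\"u, Wang \& Wu \cite{LWW} refined this to a zero-one law for shrinking targets. The second, which is our subject, is the geometric progression $x\beta^n\bmod 1$. Its metric theory begins with the following result, where $\mathcal L$ denotes Lebesgue measure.

\begin{theorem}[Weyl \cite{We}, Koksma \cite{Ko}]
For every $\beta>1$, the sequence $\{x\beta^n\}_{n\ge1}$ is uniformly distributed modulo one for $\mathcal L$-almost every $x$. For every $x\ne0$, it is uniformly distributed modulo one for $\mathcal L$-almost every $\beta>1$.
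\end{theorem}

In all these statements one of the two variables is chosen according to Lebesgue measure. We ask what remains true when both are confined to thin sets. Let
\[
D_N(x,\beta)=\sup_{I}\Big|\frac1N\#\{1\le n\le N\colon x\beta^n\bmod 1\in I\}-|I|\Big|
\]
be the discrepancy, where $I$ runs over the arcs of $\mathbb R/\mathbb Z$. For a real sequence $\{y_n\}_{n\ge1}$ and a function $\varphi\colon\mathbb N\to(0,1]$, put
\[
E_\beta(\{y_n\},\varphi)=\{x\in\mathbb R\colon \|x\beta^n-y_n\|<\varphi(n)\text{ for infinitely many }n\in\mathbb N\},
\]
where $\|\cdot\|$ is the distance to the nearest integer. We call a compactly supported measure $\mu$ \emph{$s$-Frostman} if $\mu(I)\le C|I|^s$ for some $C$ and all intervals $I$. The closest earlier contributions can be grouped by the measures they allow.
\begin{itemize}
\item Lebesgue measure:
\begin{itemize}
\item the exact order of the discrepancy, by Aistleitner \cite{Ai};
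\item shrinking targets, by Holland \& Wilson \cite{HW}.
\end{itemize}
\item Self-similar or invariant measures:
\begin{itemize}
\item equidistribution for typical $x$ in integer bases, by Cassels \cite{Ca}, Schmidt \cite{Sch}, Host \cite{Host} and Hochman \& Shmerkin \cite{HS};
\item equidistribution for typical $\beta$, by Baker \cite{Ba} and Algom, Chang, Wu \& Wu \cite{ACWW};
\item shrinking targets in integer bases, by Chow \& Yu \cite{CY}.
\end{itemize}
\item Measures with some Fourier decay:
\begin{itemize}
\item shrinking targets under pointwise decay, by Pollington, Velani, Zafeiropoulos \& Zorin \cite{PVZZ};
\item decay outside a sparse set of frequencies for measures which are non-concentrated at every location and scale, by Kaufman, Tsujii, Rossi \& Shmerkin and Khalil (see \cite{BKS}).
\end{itemize}
\end{itemize}
A mean square argument in the style of Kaufman \cite{Kau}, recalled in Section 7, bounds the dimension of the set of exceptional bases. It gives the bound $0$ for the last class of measures. For a general $s$-Frostman measure it gives only $1-s$, and we know of no better bound in the literature.

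There are three obstacles in the general case.
\begin{enumerate}
\item The exponents cannot be treated one at a time. If $x$ is close to $Q^{-1}\mathbb Z$ and $\beta^n$ is close to $Q\mathbb Z$, then $x\beta^n$ is close to an integer. This can happen on a product of two sets whose dimensions add up to nearly $1$.
\item At the scale $\beta^{-n}$, and on a long range of scales around it, both sets may look like finite sets. Then no information is gained by magnifying them.
\item The sum-product estimates of Bourgain \cite{Bo2} and of Orponen, de Saxc\'e \& Shmerkin \cite{OdSS} give cancellation for products of many \emph{independent} factors of small dimension. In $x\beta^n$ all factors but one are equal.
\end{enumerate}

We therefore study many exponents together. If $\widehat\mu$ is large at the points $\xi\beta^{m}$ for many ratios $\beta$, then, for each $m$, many of these points lie in a small approximate group. Such a group is almost stable under multiplication by the integer $m$, and this multiplication differentiates $\beta^m$ with respect to $\log\beta$. Repeated differentiation carries the branching of the set of ratios from a few coarse scales to almost all scales, which forces the groups to be large (Proposition \ref{P:sum}).

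Say that a finite Borel measure on $\mathbb R$ has \emph{positive dimension} if it vanishes on every Borel set of Hausdorff dimension zero. Our main result is the following.

\begin{theorem}\label{T:main}
Let $\mu$ be a measure of positive dimension. There is a set $\mathcal E(\mu)$ with $\hdim\mathcal E(\mu)=0$ such that the following hold for every $\beta\in(1,\infty)\setminus\mathcal E(\mu)$.

$(i)$ For $\mu$-almost every $x$, the sequence $\{x\beta^n\}_{n\ge1}$ is uniformly distributed modulo one, and $D_N(x,\beta)=O(N^{-c})$ for some $c=c(x,\beta)>0$.

$(ii)$ For every sequence $\{y_n\}$ and every non-increasing $\varphi$ with $\sum\varphi(n)=\infty$, the set $E_\beta(\{y_n\},\varphi)$ has full $\mu$-measure.
\end{theorem}

\begin{corollary}\label{C:main}
$(i)$ If $\mu$ on $\mathbb R$ and $\nu$ on $(1,\infty)$ have positive dimension, then $\{x\beta^n\}_{n\ge1}$ is uniformly distributed modulo one for $\mu\times\nu$-almost every $(x,\beta)$.

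$(ii)$ Let $X$ be a Borel set with $\hdim X>0$. For all $\beta>1$ outside a set of Hausdorff dimension zero, the points $x\in X$ for which $\{x\beta^n\}_{n\ge1}$ is uniformly distributed modulo one form a set of dimension $\hdim X$.
\end{corollary}

The hypothesis on $\mu$ cannot be dropped, since for a point mass the exceptional set has dimension one \cite{Po,BM}. Nor can the exceptional set be taken countable, or of packing dimension zero: it may be residual in an interval (Proposition \ref{P:res}).

The convergent part of the zero-one law behaves differently. For it, obstacle (1) cannot be overcome.

\begin{theorem}\label{T:conv}
Let $0<s<1$.

$(i)$ Let $\mu$ be $s$-Frostman. For all $\beta>1$ outside a set of dimension at most $1-s$, one has $\mu(E_\beta(\{y_n\},\varphi))=0$ for every $\{y_n\}$ and every $\varphi$ with $\sum\varphi(n)<\infty$.

$(ii)$ For every $0<t<1-s$ there are an $s$-Frostman probability measure $\mu$ and a non-increasing summable $\varphi$ such that $\mu(E_\beta(\{0\},\varphi))=1$ for a set of $\beta$ of dimension at least $t$.
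\end{theorem}

Erd\H{o}s \cite{Er} and Kahane \cite{Kah} proved that Bernoulli convolutions have polynomial Fourier decay outside a set of parameters of dimension zero. The estimate behind Theorem \ref{T:main} gives an analogue with boundedly many factors, in which the two-point measure is replaced by an arbitrary Frostman measure.

\begin{theorem}\label{T:EK}
For $s,\delta\in(0,1)$ there are an integer $J=O(s^{-3}\delta^{-5})$ and $\varepsilon>0$ with the following property. If $\mu$ is $s$-Frostman, then for all $\beta>1$ outside a set of Hausdorff dimension at most $\delta$,
\[
\widehat\mu(\beta\xi)\,\widehat\mu(\beta^2\xi)\cdots\widehat\mu(\beta^J\xi)=O(|\xi|^{-\varepsilon})\quad\text{as }|\xi|\to\infty.
\]
\end{theorem}

This product is the Fourier transform of a projection of $\mu\times\cdots\times\mu$ in a direction on the moment curve. For $\mathcal L$-almost every parameter, the dimension of such projections was determined by Gan, Guo \& Wang \cite{GGW}.

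\begin{remark}
Our proofs use the linearity of $x\mapsto x\beta^n$. They do not give the analogue of Theorem \ref{T:main} for the orbits $T_\beta^nx$, which we leave open.
\end{remark}

Several devices are borrowed. Passing to a uniform tree and filling its branching scales by iterated sums go back to Bourgain \cite{Bo1,Bo2}, and underlie Hochman's inverse theorem \cite{Ho}. The use of the Balog--Szemer\'edi--Gowers theorem after repeated convolution follows Bourgain \& Gamburd \cite{BG}. The selection of scales in Section 6 is a form of Pliss's lemma \cite{Pl}.

Section 2 collects the known results that we need. Section 3 proves the growth estimate for sums of geometric progressions, and Section 4 turns it into a statement on Fourier coefficients. The two parts of Theorem \ref{T:main} are proved in Sections 5 and 6. The remaining results and the examples are in Section 7.

\section{Preliminaries}

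\subsection{Notation}
We write $e(x)=e^{2\pi ix}$ and $\widehat\mu(\xi)=\int e(\xi x)\,d\mu(x)$. The Lebesgue measure of a set $A$ is also written $|A|$, and its cardinality is $\#A$. For $A\subset\mathbb Z$ and positive integers $M,m$, we write $MA=A+\cdots+A$ for the $M$-fold sumset and $m\cdot A=\{ma\colon a\in A\}$ for the dilate. The notation $f\ll g$ means $f=O(g)$.

\subsection{Frostman measures}
For $\delta\in(0,1)$, let $\mathcal M_\delta$ be the family of compactly supported measures $\nu$ with $\nu(I)\le|I|^\delta$ for all intervals $I$.

\begin{lemma}[Frostman, see \cite{Ma}]\label{L:Fro}
Every Borel set of dimension greater than $\delta$ contains the support of a nonzero $\nu\in\mathcal M_\delta$. Hence a Borel subset of $[a,b]$ which is null for every $\nu\in\mathcal M_\delta$ supported in $[a,b]$ has dimension at most $\delta$.
\end{lemma}

The points at which a finite measure has lower local dimension zero form a set of Hausdorff dimension zero. So a measure $\mu$ of positive dimension is carried by the countably many sets
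\[
\{x\in[k,k+1)\colon \mu([x-r,x+r])\le i\,r^{1/i}\text{ for all }r>0\},\qquad k\in\mathbb Z,\ i\ge2,
\]
and its restriction to each of them is Frostman. A translation of $\mu$ does not change $|\widehat\mu|$, which is all that Section 5 uses, and in the shrinking target problem it only changes $\{y_n\}$. Thus it is enough to treat Frostman probability measures on $[0,1)$. It is also enough to show, for every $\delta\in(0,1)$, that the conclusions fail on a set of bases of dimension at most $\delta$.

\subsection{Fourier estimates}

\begin{lemma}\label{L:L2}
Let $\mu$ be a measure on $[0,1]$ of mass at most $1$. For $Y\ge1$,
\[
\sum_{k\in\mathbb Z,\,|k|\le Y}\ \sup_{|\xi-k|\le1}|\widehat\mu(\xi)|^2\ll Y\sup_{|I|\le1/Y}\mu(I).
\]
\end{lemma}
\begin{proof}
By Fej\'er's kernel,
\[
\sum_{|k|\le Y}|\widehat\mu(k)|^2\ll\iint\min\{Y,Y^{-1}\|x-x'\|^{-2}\}\,d\mu(x)\,d\mu(x')\ll Y\sup_{|I|\le1/Y}\mu(I).
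\]
The same bound holds for each measure $x^r\,d\mu(x)$, $r\ge0$. Expand $e((\xi-k)x)$ in powers of $x$ and apply Minkowski's inequality.
\end{proof}

\begin{lemma}[Erd\H{o}s--Tur\'an, see {\cite[Chapter 1]{Mo}}]\label{L:ET}
Let $\lambda$ be a measure on $\mathbb R/\mathbb Z$ of mass at most $1$. For every arc $I$ and every integer $Z\ge1$,
\[
\big|\lambda(I)-|I|\,\lambda(\mathbb R/\mathbb Z)\big|\ll\frac1Z+\sum_{h=1}^Z\frac{|\widehat\lambda(h)|}{h}.
\]
\end{lemma}

\subsection{Approximate groups}
A finite symmetric set $H\subset\mathbb Z$ containing $0$ is a \emph{$K$-approximate group} if $H+H\subset H+X$ for some $X$ with $\#X\le K$.

\begin{lemma}[Balog--Szemer\'edi--Gowers, see {\cite[Chapter 2]{TV}}]\label{L:BSG}
Let $A\subset\mathbb Z$ be finite and nonempty, and let $K\ge2$. If $\|1_A*1_A\|_2^2\ge(\#A)^3/K$, then there are a $K^{O(1)}$-approximate group $H$ and $x\in\mathbb Z$ with $\#H\le K^{O(1)}\#A$ and $\#(A\cap(x+H))\ge K^{-O(1)}\#A$. The implied constants are absolute.
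\end{lemma}

We need two standard facts about these groups.

\begin{lemma}\label{L:wBSG}
There is an absolute constant $C_1$ with the following property. Let $R$ be large and $\log R\le K\le R$. Let $\rho$ be a probability measure on $\mathbb Z$ with at most $R^2$ atoms and $\|\rho*\rho\|_2\ge K^{-1}\|\rho\|_2$. Then there are a $K^{C_1}$-approximate group $H$ and $x\in\mathbb Z$ with $\#H\le K^{C_1}\|\rho\|_2^{-2}$ and $\rho(x+H)\ge K^{-C_1}$.
\end{lemma}
\begin{proof}
The atoms of mass at most $R^{-5}$ have total mass at most $R^{-3}$. Split the others into $O(\log R)$ sets on each of which $\rho$ varies by a factor at most $2$. For one of these sets $A$, the measure $\rho'=\rho1_A$ satisfies $\|\rho'*\rho\|_2\ge K^{-3}\|\rho\|_2$. Plancherel's theorem and the inequalities of Cauchy--Schwarz and Young give $\|\rho'*\rho\|_2^2\le\|\rho'*\rho'\|_2\|\rho\|_2$. Hence
\[
K^{-6}\|\rho'\|_2\le K^{-6}\|\rho\|_2\le\|\rho'*\rho'\|_2\le\rho(A)\|\rho'\|_2\le2(\#A)^{-1/2}.
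\]
It follows that $\rho(A)\ge K^{-6}$, $\#A\le4K^{12}\|\rho\|_2^{-2}$ and $\|1_A*1_A\|_2^2\gg K^{-12}(\#A)^3$. Apply Lemma \ref{L:BSG}.
\end{proof}

\begin{lemma}\label{L:dil}
If $H$ is a $K$-approximate group and $1\le c_1,\dots,c_r\le c$ are integers, then
$\#(c_1\cdot H+\cdots+c_r\cdot H)\le K^{r(1+2\log_2c)}\#H$.
\end{lemma}
\begin{proof}
If $m\cdot H\subset H+X'$, then both $(2m)\cdot H$ and $(2m+1)\cdot H$ lie in $H+X+X+2\cdot X'$. By induction, $m\cdot H$ is covered by $K^{2\log_2m}$ translates of $H$. Finally, $rH$ is covered by $K^r$ translates of $H$.
\end{proof}

\subsection{Conditional Borel--Cantelli lemma}

\begin{lemma}\label{L:Levy}
Let $\{\mathcal G_i\}$ be an increasing sequence of $\sigma$-algebras in a probability space.

$(i)$ If $A_i\in\mathcal G_{i+1}$, then almost every point with $\sum\mathbb P(A_i\mid\mathcal G_i)=\infty$ lies in infinitely many $A_i$.

$(ii)$ If $Y_i\ge0$ are integrable, then $\sum\mathbb E(Y_i\mid\mathcal G_i)=\infty$ at almost every point with $\sum Y_i=\infty$.
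\end{lemma}

Item $(i)$ is L\'evy's theorem \cite[12.15]{Wi}. For $(ii)$, the sum of the $Y_i$ over those $i$ with $\sum_{j\le i}\mathbb E(Y_j\mid\mathcal G_j)\le K$ has expectation at most $K$, and so is almost surely finite for every $K\in\mathbb N$.

\section{Sums of geometric progressions}

In this section a base is written as $e^u$. We show that geometric progressions with many different ratios generate very large sumsets, whatever their initial terms $\xi_u$ are.

\begin{proposition}\label{P:sum}
Let $0<\delta<1$ and $0<\sigma<1/10$. There are integers $J=O(\delta^{-5}\sigma^{-3})$ and $M$ and a number $\theta>0$, depending only on $\delta,\sigma$, such that the following holds for $b\ge1$ and $R\ge R_0(\delta,\sigma,b)$. Let $\omega$ be a measure on a finite set $U\subset[0,b]$ with
\begin{equation}\label{E:omega}
\omega(U)\ge R^{-\theta},\qquad \omega(I)\le|I|^\delta\quad\text{for all intervals with }|I|\ge1/R.
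\end{equation}
Let $\xi_u\in[R,2R]$ for $u\in U$, and let $1\le m_1<\cdots<m_J\le\log R$ be integers. Put
\[
A_j=\{\lfloor\xi_ue^{um_j}\rfloor\colon u\in U\},\qquad S_j=MA_j+m_j\cdot(MA_j)+\cdots+m_j^{J-1}\cdot(MA_j).
\]
Then $\prod_{j=1}^J\#S_j\ge R^{(1-6\sigma)J}$.
\end{proposition}

We regard $\xi_ue^{uz}$ as a function of $z$, and set $z=m_j$ only at the end. The strategy is as follows.
\begin{itemize}
\item The set $U$ branches at a positive proportion of the scales. At one such scale, sums of many differences fill out a long progression.
\item When $u$ stays in an interval of length $q^{-\tau}$, the natural variable is $y=q^{-\tau}z$. Multiplication by $z$ then shifts the logarithmic scale by $\tau$.
\item For a suitable $\tau$, the shifts of the branching scales by multiples of $\tau$ cover almost all scales.
\end{itemize}
The last point comes from a mean square estimate.

\begin{lemma}\label{L:period}
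Let $A\subset\mathbb R$ and $T\subset[\tau_1,\tau_2]\subset(0,\infty)$ be compact sets of positive measure. There is $\tau\in T$ such that the complement of $A+\tau\mathbb Z$ has density at most $\tau_2^3/(\tau_1|A||T|)$.
\end{lemma}
\begin{proof}
Let $\eta(\tau)$ be this density. The $\tau$-periodic function $\sum_k1_A(t+k\tau)$ has mean $|A|/\tau$ and variance $\tau^{-2}\sum_{a\ne0}|\widehat{1_A}(a/\tau)|^2$. Thus $\eta(\tau)\le|A|^{-2}\sum_{a\ne0}|\widehat{1_A}(a/\tau)|^2$. Substituting $\zeta=a/\tau$ and using Plancherel's theorem,
\[
\int_{\tau_1}^{\tau_2}\eta(\tau)\frac{d\tau}{\tau^2}\le\frac1{|A|^2}\int_{\mathbb R}|\widehat{1_A}(\zeta)|^2\sum_{\tau_1|\zeta|\le a\le\tau_2|\zeta|}\frac1a\,d\zeta\le\frac{\tau_2}{\tau_1|A|}.
\]
So the average of $\eta$ over $T$ is at most $\tau_2^3/(\tau_1|A||T|)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:sum}]
Put
\[
\alpha=10^{-4}\delta^4\sigma^2,\qquad D=\lceil10/(\alpha\delta)\rceil,\qquad J=\lceil2D/\sigma\rceil,\qquad\theta=\alpha\delta/20,
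\]
and fix an integer $q$ with $q^\theta\ge3$ and $q^{\delta/10}\ge2D$. Write $R=q^N$ with $N$ real, and set
\[
n_1=\lceil\alpha N\rceil,\qquad n_2=\lceil12n_1/\delta\rceil,\qquad n_3=2n_2,\qquad w=\lfloor\sigma N\rfloor.
\]
For large $R$ we have
\begin{equation}\label{E:sizes}
2n_3+2\le\delta w/10,\qquad 128\,n_2\le\sigma\delta^3w.
\end{equation}
Below, $o(1)$ refers to $R\to\infty$ and is uniform in the data. The proof has five steps.

\textbf{Step 1.} We pass to a uniform tree. Put $v_u=\xi_u/R\in[1,2]$. For $0\le n\le n_3$, the \emph{cells of level $n$} are the nonempty level sets of $\lfloor q^nu\rfloor$ in $U$. For $n_3<n\le w$, they are the nonempty level sets of the pair of indices
\[
\big(\lfloor q^nu\rfloor,\ \lfloor q^{n-2n_1}v_u\rfloor\big).
\]
The \emph{children} of a cell are the cells of the next level contained in it.

A cell of level $n<n_3$ has at most $q$ children. Call it \emph{thick} if it has at least $2D$, and \emph{thin} otherwise. A cell of level $n_3<n<w$ has at most $q^2$ children. Call it \emph{horizontal} if the first indices of two children differ by at least $2$. Call it \emph{vertical} if it is not horizontal and the second indices of two children differ by at least $2$. Otherwise call it \emph{thin}; it then has at most $4$ children.

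For $n=w-1,w-2,\dots,0$ in turn, omitting $n_3$, keep only the cells of level $n$ of the type that currently has the largest mass. This removes whole subtrees, so the types at the levels already treated do not change. We obtain a subset of mass at least $3^{-w}R^{-\theta}\ge R^{-2\theta}$ in which the type of a cell depends only on its level. From now on we work in this subset. By \eqref{E:omega}, it has at least $q^{0.9\delta n}$ cells of level $n$ whenever $n_1\le n\le w$.

Let $n\in\{n_1,n_2\}$. If $t$ of the levels less than $n$ are thick, there are at most $(b+1)(2D)^nq^t$ cells of level $n$. So $t\ge0.8\delta n-O(1)$, and
\begin{equation}\label{E:thick}
\text{at least $\delta n/4$ levels in $[\delta n/4,n)$ are thick.}
\end{equation}
Similarly, if $t$ levels are horizontal or vertical, there are at most $(b+1)q^{2n_3+2}4^wq^{2t}$ cells of level $w$. By \eqref{E:sizes}, $t\ge\delta w/4$. Hence there is a set $\mathbb S\subset(n_3,w)$ of at least $\delta w/8$ levels which are either all vertical or all horizontal.

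\textbf{Step 2.} We choose the period. Put $n_*=n_1$ and $\iota=0$ in the vertical case, and $n_*=n_2$ and $\iota=1$ in the horizontal case. Let $A=\bigcup_{n\in\mathbb S}[n,n+1]$, and let $T$ be the union of the intervals $[n,n+1]$ over the thick levels $n\in[\delta n_*/4,n_*)$. By Lemma \ref{L:period}, \eqref{E:thick} and \eqref{E:sizes}, there is $\tau\in T$ such that
\begin{equation}\label{E:cover}
A+\tau\mathbb Z\text{ has density at least }1-\frac{128n_*}{\delta^3w}\ge1-\sigma.
\end{equation}
We have $\tau\le n_1$ in the vertical case and $\tau\ge3n_1$ in the horizontal case. Put
\[
\bar\tau=\max\{\tau,2n_1\},\qquad d=\lfloor(1-2\sigma)N/\tau\rfloor.
\]
Since $\alpha\delta N/4\le\tau\le\sigma N$,
\begin{equation}\label{E:d}
D\tau\ge2N,\qquad d\le D,\qquad(1-3\sigma)N\le d\tau\le(1-\sigma)N-w.
\end{equation}

\textbf{Step 3.} We describe the differences inside a cell. Take a thick level $n'$ with $\tau\in[n',n'+1]$ and a cell of that level. Let $u_0$ be its least element. For $u$ in this cell put
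\[
h_u=q^\tau(u-u_0)\in[0,q],\qquad f_u(y)=v_ue^{h_uy}.
\]
Choose $d$ children of the cell whose indices differ pairwise by at least $2$. In the $l$-th of them choose a cell $Q_l$ of level $n_3+1$, and let $h^{(l)}$ be the value of $h_u$ at one point of $Q_l$. The numbers $h^{(l)}$ are $1/q$-separated, and $h_u=h^{(l)}+o(1)$ on $Q_l$. By Vandermonde's determinant, there is $c_0=c_0(q,D)>0$ such that for all real $\gamma_1,\dots,\gamma_d$,
\begin{equation}\label{E:Vdm}
\max_{0\le r<d}\Big|\frac1{r!}\sum_{l=1}^d\gamma_l\,(h^{(l)})^r\Big|\ge c_0\max_l|\gamma_l|.
\end{equation}

For a power series $G(y)$, let $|G|_J$ be the largest modulus of its coefficients of $1,y,\dots,y^{J-1}$. If $u,u'\in Q_l$ lie in the same cell of level $n>n_3$, then $|v_u-v_{u'}|\le q^{2n_1-n}$ and $|h_u-h_{u'}|\le q^{\tau-n}$. So, for some $C=C(q,J)$,
\begin{equation}\label{E:diam}
|f_{u'}-f_u|_J\le Cq^{\bar\tau-n}.
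\end{equation}
Moreover, each cell of level $n\in\mathbb S$ in $Q_l$ has a \emph{lower} and an \emph{upper} child such that, for all $u$ in the lower one and $u'$ in the upper one,
\begin{equation}\label{E:diff}
f_{u'}-f_u=q^{\bar\tau-n}\big(\gamma\,y^\iota e^{h^{(l)}y}+o(1)\big),\qquad\gamma=\gamma(u,u')\in[1/q,2],
\end{equation}
with the error measured by $|\cdot|_J$. To see this, take the two children from the definition of the type, ordered by the relevant index, and write
\[
f_{u'}-f_u=(v_{u'}-v_u)e^{h_{u'}y}+v_u(e^{h_{u'}y}-e^{h_uy}).
\]
In the vertical case the first term gives \eqref{E:diff} with $\gamma=q^{n-2n_1}(v_{u'}-v_u)$, and the second is $O(q^{\bar\tau-n-n_1})$. In the horizontal case the second term gives \eqref{E:diff} with $\gamma=v_uq^n(u'-u)$, and the first is $O(q^{\bar\tau-n-n_1})$.

\textbf{Step 4.} We construct many sums. Fix an integer $L\ge2$, depending only on $\delta,\sigma$, so large that
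\[
P:=\Big\lfloor\frac{c_0q^{L-2}}{4CJD}\Big\rfloor\ge q^{(1-\sigma)L},
\]
and put $M=DP$. Consider the compact set $\Theta=\bigcup_{0\le k<J-D}(k\tau-A)$. Since $A\subset[0,w]$, it coincides with $\tau\mathbb Z-A$ on $[0,(J-D)\tau-w)$. By \eqref{E:cover} and \eqref{E:d},
\[
|\Theta|\ge(1-\sigma)\big((J-D)\tau-w-\tau\big)\ge(1-\sigma)(J-2D)\tau\ge(1-\sigma)^2J\tau.
\]
Choose greedily points $t_1>\cdots>t_K$ of $\Theta$, with gaps at least $L$, such that $K\ge|\Theta|/L$. For each $i$ fix $0\le k_i<J-D$ and $r_i\in\mathbb S$ with
\[
t_i\le k_i\tau-r_i\le t_i+1.
\]
Then
\begin{equation}\label{E:gap}
k_{i'}\tau-r_{i'}\le k_i\tau-r_i+1-L\qquad\text{for }i'>i.
\end{equation}
In particular, $r_{i'}>r_i$ whenever $i'>i$ and $k_{i'}=k_i$.

Let $\mathbf a=(a_{i,l})\in\{0,\dots,P\}^{K\times d}$. For $0\le k<J-D$, $1\le l\le d$ and $1\le p\le P$, we define a point $u=u(k,l,p;\mathbf a)$ by descending the tree from $Q_l$. At a level $r_i$ with $k_i=k$, pass to the upper child if $p\le a_{i,l}$ and to the lower child otherwise. At any other level, pass to the child containing the least element of the current cell. At level $w$, take the least element. Summing over all triples $(k,l,p)$, put
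\[
G_{\mathbf a}(y)=\sum q^{k\tau}y^kf_u(y),\qquad F_{\mathbf a}(z)=\sum z^k\xi_ue^{uz}=Re^{u_0z}G_{\mathbf a}(q^{-\tau}z).
\]
By \eqref{E:d}, the number of arrays $\mathbf a$ is
\begin{equation}\label{E:count}
(P+1)^{Kd}\ge q^{(1-\sigma)^3J\tau d}\ge R^{(1-6\sigma)J}.
\end{equation}

\textbf{Step 5.} We show that the sums are separated. Let $\mathbf a\ne\mathbf a'$, and let $i$ be the first index at which their rows differ. Put $\Lambda=q^{\bar\tau+k_i\tau-r_i}$.

Consider first a triple with $k=k_i$ and $\min\{a_{i,l},a'_{i,l}\}<p\le\max\{a_{i,l},a'_{i,l}\}$. Its two descents reach the same cell of level $r_i$ and then part, so \eqref{E:diff} applies. For a fixed $l$, all these triples contribute with the same sign.

For any other triple, the two descents either coincide or reach the same cell of a level $r_{i'}$ with $i'>i$ and $k_{i'}=k$. By \eqref{E:diam} and \eqref{E:gap}, such a triple contributes at most $Cq^{1-L}\Lambda$. There are at most $JDP$ triples, and $JDP\cdot Cq^{1-L}\le c_0/(4q)$. Therefore
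\[
\Big|G_{\mathbf a}-G_{\mathbf a'}-\Lambda\,y^{k_i+\iota}\sum_{l=1}^d\gamma_le^{h^{(l)}y}\Big|_J\le\Big(\frac{c_0}{4q}+o(1)\Big)\Lambda
\]
for some real $\gamma_l$ with $\max_l|\gamma_l|\ge1/q$. By \eqref{E:Vdm}, there is $r\le k_i+d<J$ such that the coefficient of $y^r$ in $G_{\mathbf a}-G_{\mathbf a'}$ has modulus at least $c_0\Lambda/(2q)$.

Let $\Pi(z)$ be the Taylor polynomial of degree $J-1$ of $R(G_{\mathbf a}-G_{\mathbf a'})(q^{-\tau}z)$. By \eqref{E:d}, its coefficient of $z^r$ has modulus
\[
\gg Rq^{-r\tau}\Lambda\ge Rq^{-d\tau-w}\ge R^\sigma.
\]
Lagrange interpolation at the distinct integers $m_1,\dots,m_J$ gives a $j$ with $|\Pi(m_j)|\gg R^\sigma(\log R)^{-J}$. Since $J-k>D$ and $0\le u-u_0\le q^{1-\tau}$ in every summand, the Taylor remainder at $m_j$ is $O(Rq^{-D\tau}(\log R)^J)=o(1)$. As $e^{u_0m_j}\ge1$, we get
\[
|F_{\mathbf a}(m_j)-F_{\mathbf a'}(m_j)|\ge R^{\sigma/2}.
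\]

Replacing each $\xi_ue^{um_j}$ by its integer part changes $F_{\mathbf a}(m_j)$ by $O((\log R)^J)$. So different arrays give different integer vectors. Each power $m_j^k$ occurs at most $M$ times in the $j$-th coordinate, so these vectors lie in one translate of $S_1\times\cdots\times S_J$. Now \eqref{E:count} completes the proof.
\end{proof}

\section{Large Fourier coefficients in parameter space}

We now show that few ratios $\beta$ admit a geometric progression of large Fourier coefficients. Section 5 needs the dependence on the range $W$ of the exponents, and Section 6 needs a different measure for each exponent.

\begin{proposition}\label{P:key}
Let $s,\delta\in(0,1)$. There are integers $J=O(s^{-3}\delta^{-5})$ and $C_0$, depending only on $s,\delta$, such that the following holds for $b>1$ and $R\ge R_0(s,\delta,b)$. Let $W\ge2$ be an integer with $W^{2C_0}\le\log R$, and put $\varepsilon=W^{-C_0}$. Let $1\le m_1<\cdots<m_J\le W$ be integers, and let $\mu_1,\dots,\mu_J$ be measures on $[0,1]$ of mass at most $1$ with
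\begin{equation}\label{E:single}
\mu_j(I)\le R^{-s}\quad\text{for all intervals with }|I|\le1/R.
\end{equation}
Let $\mathcal B$ be the compact set of $\beta\in[1,b]$ for which there is $\xi\in[R,2R]$ with
\[
|\widehat{\mu_j}(\xi\beta^{m_j})|\ge R^{-\varepsilon}\quad\text{for all }1\le j\le J.
\]
Then $\nu(\mathcal B)\le R^{-\varepsilon}$ for every $\nu\in\mathcal M_\delta$.
\end{proposition}

\begin{proof}
Take $J,M,\theta$ from Proposition \ref{P:sum} with $\sigma=s/24$. Put $T=\lceil C_2\log_2W\rceil$ and $K=R^{1/(2T)}$, where $C_2=C_2(s,\delta)$ is so large that
\begin{equation}\label{E:K}
K^{C_1J}\le R^{\theta/2},\qquad K^{4C_1J^2M\log_2W}\le R^{s/6}.
\end{equation}
Then choose $C_0$ so that $\varepsilon\le\theta/4$ and $2^{T+3}\varepsilon\le s/4$ for all $W\ge2$. Both $W$ and $2^T$ are at most $1/\varepsilon\le\sqrt{\log R}$. So $b^W=R^{o(1)}$, and for large $R$ we have $K\ge\log R$ and $\eta:=R^{-\varepsilon}\le1/2$. Suppose that $\nu(\mathcal B)>\eta$.

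\textbf{Step 1.} We discretize $\mathcal B$. Partition $[0,\infty)$ into intervals of length $1/R$. In each interval that meets $\log\mathcal B$, choose a point $u\in\log\mathcal B$. Give it mass $(3b)^{-1}$ times the $\nu$-measure of the corresponding part of $\mathcal B$. This defines a measure $\omega$ on a finite set $U$, which satisfies the second condition in \eqref{E:omega}.

Let $\xi_u$ witness that $e^u\in\mathcal B$, and put $V_j(u)=\xi_ue^{um_j}$. After passing to one of $4^J$ subsets of $U$, we may assume that for each $j$ the numbers $\widehat{\mu_j}(V_j(u))$ lie in a single quadrant. Every convex combination of them then has modulus at least $\eta/2\ge\eta^2$. We still have $\omega(U)\ge R^{-\theta/2}$.

\textbf{Step 2.} We find an approximate group for one exponent. Fix $j$ and a subset $U'\subset U$ of positive mass. Let $V=V_j(u)$, where $u$ is chosen according to the normalized restriction of $\omega$ to $U'$. For $1\le i\le T+1$, let $\Sigma_i$ be a signed sum of $2^i$ independent copies of $V$, half of them with each sign. Let $\rho_i$ be the law of the same signed sum of their integer parts. Then $\rho_{i+1}=\rho_i*\rho_i$, and $\rho_i$ is supported on integers of modulus at most $R^{1+o(1)}$.

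By H\"older's inequality and Step 1,
\[
\mathbb E\,\widehat{\mu_j}(\Sigma_i)=\int|\mathbb E\,e(xV)|^{2^i}\,d\mu_j(x)\ge|\mathbb E\,\widehat{\mu_j}(V)|^{2^i}\ge\eta^{2^{i+1}}\ge R^{-s/8}.
\]
On the other hand, by the Cauchy--Schwarz inequality, Lemma \ref{L:L2} and \eqref{E:single},
\[
\mathbb E\,\widehat{\mu_j}(\Sigma_i)\le\sum_n\rho_i(n)\sup_{|\xi-n|\le2^i}|\widehat{\mu_j}(\xi)|\le\|\rho_i\|_2\,R^{(1-s)/2+o(1)}.
\]
Thus $R^{s/2-1}\le\|\rho_i\|_2^2\le1$ for $1\le i\le T+1$. In particular, there is $i\le T$ with $\|\rho_{i+1}\|_2\ge K^{-1}\|\rho_i\|_2$. Lemma \ref{L:wBSG} gives a $K^{C_1}$-approximate group $H_j$ with
\[
\#H_j\le K^{C_1}R^{1-s/2},
\]
a translate of which has $\rho_i$-mass at least $K^{-C_1}$. Now $\rho_i$ is an average of translates of the law of $\lfloor V\rfloor$. So there is $U''\subset U'$ with $\omega(U'')\ge K^{-C_1}\omega(U')$ on which $\lfloor V_j\rfloor$ takes its values in one translate of $H_j$.

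\textbf{Step 3.} Apply Step 2 for $j=1,\dots,J$ in turn. By \eqref{E:K}, the final subset of $U$ has mass at least $R^{-\theta}$. Form the sets $A_j$ and $S_j$ of Proposition \ref{P:sum} from this subset. Each $A_j$ lies in a translate of $H_j$. Lemma \ref{L:dil}, with $r=JM$ and $c=W^J$, and \eqref{E:K} give
\[
\#S_j\le K^{3C_1J^2M\log_2W}\,\#H_j\le R^{1-s/3}.
\]
But Proposition \ref{P:sum} gives $\prod_j\#S_j\ge R^{(1-s/4)J}$, a contradiction.
\end{proof}

\section{Equidistribution Part of Theorem \ref{T:main}}

Let $\mu$ be an $s$-Frostman probability measure on $[0,1)$, and let $\delta\in(0,1)$. For large $R$, the measure $\mu$ satisfies \eqref{E:single} with exponent $s/2$. Take $J$ and $C_0$ from Proposition \ref{P:key} for the pair $(s/2,\delta)$, and put $c=1/(3C_0)$.

\begin{lemma}\label{L:window}
For every $\beta>1$ outside a set of dimension at most $\delta$, the following holds for all sufficiently large $\xi$: fewer than $J$ integers $1\le m\le(\log\xi)^c$ satisfy
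\[
|\widehat\mu(\xi\beta^m)|\ge\exp\big(-(\log\xi)^{1/3}\big).
\]
\end{lemma}
\begin{proof}
Fix an integer $b>1$. For $R=2^r$ take $W=\lfloor(\log R)^{1/(2C_0)}\rfloor$, so that $R^{-\varepsilon}\le\exp(-\sqrt{\log R})$. Let $\mathcal B_r$ be the union of the sets $\mathcal B$ of Proposition \ref{P:key}, with all $\mu_j=\mu$, over all choices of the exponents. For $\nu\in\mathcal M_\delta$ and large $r$,
\[
\nu(\mathcal B_r)\le W^J\exp\big(-\sqrt{r\log2}\big),
\]
which is summable. By the Borel--Cantelli lemma and Lemma \ref{L:Fro}, the set $\limsup\mathcal B_r$ has dimension at most $\delta$. Every $\beta\in(1,b]$ outside it has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}: the equidistribution part]
Fix $\beta$ as in Lemma \ref{L:window}. If $N$ is large, then $\log(\xi\beta^n)\ge N^{1/3}$ for all $\xi\ge\beta-1$ and $n\ge\lfloor\sqrt N\rfloor$. Cut the integers in $(\sqrt N,N]$ into blocks of length $\lfloor N^{c/3}\rfloor$, the last one possibly shorter, and apply the lemma to each block. Uniformly in $\xi\ge\beta-1$, this gives
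\[
\sum_{n=1}^N|\widehat\mu(\xi\beta^n)|\ll\sqrt N+JN^{1-c/3}+N\exp(-N^{1/9})\ll N^{1-c/3}.
\]
Hence, uniformly in $h\in\mathbb N$,
\[
\int\Big|\sum_{n=1}^Ne(hx\beta^n)\Big|^2d\mu(x)\le N+2\sum_{k=1}^N\sum_{n=1}^N\big|\widehat\mu\big(h(\beta^k-1)\beta^n\big)\big|\ll N^{2-c/3}.
\]
Lemma \ref{L:ET} with $Z=N$ now yields $\int D_N(x,\beta)\,d\mu(x)\ll N^{-c/6}\log N$.

Put $A=\lceil24/c\rceil$ and $N_k=k^A$. Then $\sum_kN_k^{c/12}D_{N_k}(x,\beta)$ is integrable, so $D_{N_k}(x,\beta)=O(N_k^{-c/12})$ for $\mu$-almost every $x$. For such $x$ and $N_k\le N<N_{k+1}$,
\[
D_N(x,\beta)\le D_{N_k}(x,\beta)+\frac{N-N_k}{N}=O(N^{-1/A}).
\]
The reductions in Subsection 2.2 finish the proof.
\end{proof}

\section{Divergent Part of Theorem \ref{T:main}}

Let $\mu$ be an $s$-Frostman probability measure on $[0,1)$, and put $\sigma=s/2$. Fix $\delta\in(0,1)$ and $1<a<b$. It suffices to prove $(ii)$ for all $\beta\in[a,b]$ outside a set of dimension at most $\delta$ that does not depend on $\varphi$ or $\{y_n\}$.

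The discrepancy bound does not detect targets as small as $1/n$. Our strategy is to count only the hits which occur on \emph{light} intervals, whose mass is much smaller than that of their ancestors. Lightness does not depend on $\beta$, so Proposition \ref{P:key} gives the conditional probability of such a hit. Lightness also prevents hits at nearby times from clustering.

\subsection{Light intervals}
Let $\mathcal D_m$ be the partition of $[0,1)$ into dyadic intervals of length $2^{-m}$. Let $\mathcal F_m$ be the $\sigma$-algebra it generates, and $I_m(x)$ its member containing $x$. Probabilities and expectations refer to $\mu$. Put $\kappa=\lceil\log_2b\rceil+1$. Call $I\in\mathcal D_m$ \emph{light} if
\begin{equation}\label{E:light}
\mu(I)\le2^{\sigma(\kappa+m'-m)}\mu(I')\quad\text{whenever }0\le m'\le m\text{ and }I\subset I'\in\mathcal D_{m'}.
\end{equation}
Let $G_m$ be the union of the light intervals in $\mathcal D_m$.

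\begin{lemma}\label{L:Pliss}
There is $c_1=c_1(s)>0$ such that, for $\mu$-almost every $x$, the set of $m$ with $x\in G_m\cap G_{m+1}\cap\cdots\cap G_{m+\kappa}$ has lower density at least $c_1$.
\end{lemma}
\begin{proof}
Put $X_m=\log_2\big(\mu(I_{m-1}(x))/\mu(I_m(x))\big)\ge0$. Then $\mathbb P(X_m>t\mid\mathcal F_{m-1})\le2^{1-t}$. By the strong law for martingale differences with bounded variances, there is an absolute $C$ such that almost surely $\sum_{m\le N}X_m^2\le CN$ for all large $N$.

Let $\Sigma_m=-\log_2\mu(I_m(x))-\sigma m$. Then $\Sigma_0=0$, and $\Sigma_m\ge\sigma m-O(1)$ by the Frostman condition. Call $m\ge1$ a record if $\Sigma_m>\Sigma_{m'}$ for all $m'<m$. The running maximum of $\Sigma_m$ increases only at records, and then by at most $X_m$. So the number $r_N$ of records up to a large $N$ satisfies
\[
\sigma N-O(1)\le\sum_{m\le N,\ m\text{ a record}}X_m\le(r_N\cdot CN)^{1/2}.
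\]
Thus the records have lower density at least $\sigma^2/C$. At a record $m$ we have $\mu(I_m(x))\le2^{\sigma(m'-m)}\mu(I_{m'}(x))$ for all $m'\le m$, so $I_m(x),\dots,I_{m+\kappa}(x)$ are light.
\end{proof}

\subsection{Good and bad exponents}
Put $c_2=c_1(\log_2a)/(\kappa+1)$. Take $J$ from Proposition \ref{P:key} for the pair $(\sigma/2,\delta)$. Fix an integer $W\ge\max\{J,2J/c_2\}$, and let $\varepsilon$ be the corresponding exponent. For large $i$ define
\[
n_i=\lfloor i\log^2i\rfloor,\qquad\mathbb K_i=(n_i,n_{i+1}]\cap\mathbb N,\qquad g_i=g_i(\beta)=\lfloor n_{i-1}\log_2\beta\rfloor.
\]
Note that $\#\mathbb K_i\sim\log^2i$. For a dyadic interval $I$ of positive mass, let $\mu_{I,m}$ be the restriction of $\mu/\mu(I)$ to $I\cap G_m$.

Let $I\in\mathcal D_{g_i}$. Call $n\in\mathbb K_i$ \emph{bad} for $(\beta,I)$ if there are integers $h,m$ with
\begin{equation}\label{E:bad}
1\le h\le n^3,\qquad0\le m-n\log_2\beta\le3\log_2n,\qquad|\widehat{\mu_{I,m}}(h\beta^n)|>n^{-4},
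\end{equation}
and \emph{good} otherwise. We use the same words for $(\beta,x)$ when $x\in I$. This notion involves neither $\varphi$ nor $\{y_n\}$.

\begin{lemma}\label{L:bad}
For every $\beta\in[a,b]$ outside a set of dimension at most $\delta$, and for $\mu$-almost every $x$, the exponents which are bad for $(\beta,x)$ have upper density at most $c_2/2$.
\end{lemma}
\begin{proof}
Let $p_i(\beta)$ be the total mass of the intervals $I\in\mathcal D_{g_i}$ for which some $W$ consecutive elements of $\mathbb K_i$ include $J$ bad ones. This is a Borel function of $\beta$.

For such a pair $(\beta,I)$, record the following data:
\begin{itemize}
\item the level $g=g_i(\beta)$;
\item the bad exponents, written as $n^*+l_j$ with $n_i\le n^*<n_{i+1}$ and $1\le l_1<\cdots<l_J\le W$;
\item integers $h_j,m_j$ which satisfy \eqref{E:bad} for $n^*+l_j$;
\item a power of two $R$ with $\xi:=Z2^{-g}\beta^{n^*}\in[R,2R]$, where $Z=n_{i+1}^3$.
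\end{itemize}
There are $i^{O(1)}$ possibilities for these data. Those which occur satisfy
\[
\log R\asymp\log^2i,\qquad Z=R^{o(1)},\qquad2^{m_j-g}=R^{1+o(1)}.
\]

Fix the data and $I\in\mathcal D_g$. Let $\mu_j$ be the image of $\mu_{I,m_j}$ under the map $x\mapsto h_jZ^{-1}2^g(x-\min I)$. It is a measure on $[0,1]$ which does not depend on $\beta$. The preimage of an interval of length $1/R$ meets at most $R^{o(1)}$ members of $\mathcal D_{m_j}$. By \eqref{E:light}, each of them has $\mu_{I,m_j}$-mass $O(2^{-\sigma(m_j-g)})$. So, for large $i$, \eqref{E:single} holds with exponent $\sigma/2$. Also, for each $\beta$ giving these data,
\[
|\widehat{\mu_j}(\xi\beta^{l_j})|=|\widehat{\mu_{I,m_j}}(h_j\beta^{n^*+l_j})|>n_{i+1}^{-4}\ge R^{-\varepsilon}\qquad(1\le j\le J).
\]
By Proposition \ref{P:key}, these $\beta$ form a set of $\nu$-measure at most $R^{-\varepsilon}$ for any $\nu\in\mathcal M_\delta$. Sum over $I$ with the weights $\mu(I)$, and then over the data. For some $c'>0$ we get
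\[
\int_{[a,b]}p_i\,d\nu\le i^{O(1)}\exp(-c'\log^2i).
\]
By Lemma \ref{L:Fro}, $\sum_ip_i(\beta)<\infty$ outside a set of dimension at most $\delta$. For such $\beta$, the Borel--Cantelli lemma shows that almost surely the bad exponents have upper density at most $J/W\le c_2/2$.
\end{proof}

\subsection{Measure of the sets of hits}
Fix $\beta$ as in Lemma \ref{L:bad}, a sequence $\{y_n\}$, and a non-increasing $\varphi$ with $\sum\varphi(n)=\infty$. Put
\[
\psi(n)=\max\big\{n^{-2},\min\{\varphi(n),n^{-1}\}\big\},\qquad m(n)=\big\lceil\log_2(\beta^n/\psi(n))\big\rceil+2.
\]
Then $\psi$ is non-increasing, and $\sum\psi(n)=\infty$ by Cauchy's condensation test. The sequence $m(n)$ is non-decreasing, and for $n\ge8$ the integer $m(n)$ lies in the range allowed in \eqref{E:bad}.

Let $F_n$ be the union of the light intervals in $\mathcal D_{m(n)}$ which meet the set
\[
\Gamma_n=\{x\colon\|x\beta^n-y_n\|\le\psi(n)/2\}.
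\]
Since $2^{-m(n)}\beta^n\le\psi(n)/4$, we have $\|x\beta^n-y_n\|<\psi(n)$ on $F_n$.

\begin{proposition}\label{P:moments}
$(i)$ If $i$ is large and $n\in\mathbb K_i$ is good for $(\beta,I)$, then
\[
\mu(F_n\cap I)\ge\psi(n)\mu(G_{m(n)}\cap I)-O(n^{-3})\mu(I).
\]
$(ii)$ If $n'<n$ and $I'\in\mathcal D_{m(n')}$, then
\[
\mu(F_n\cap I')\ll\big(\beta^{-\sigma(n-n')}+n^{-\sigma}\big)\mu(I').
\]
\end{proposition}
\begin{proof}
$(i)$ We have $F_n\supset G_{m(n)}\cap\Gamma_n$. Apply Lemma \ref{L:ET}, with $Z=n^3$, to the image of $\mu_{I,m(n)}$ under $x\mapsto x\beta^n\bmod1$.

$(ii)$ Put $g=\max\{m(n'),\lceil n\log_2\beta\rceil\}\le m(n)$, and split $I'$ into intervals $I''\in\mathcal D_g$. Each has length at most $\beta^{-n}$. So it meets $O(1)$ components of $\Gamma_n$, and these have length $\psi(n)\beta^{-n}\le8\cdot2^{-m(n)}$. Hence $F_n\cap I''$ consists of $O(1)$ light intervals, and \eqref{E:light} gives $\mu(F_n\cap I'')\ll2^{\sigma(g-m(n))}\mu(I'')$. It remains to note that $2^{g-m(n)}\ll\max\{\beta^{n'-n},1/n\}$.
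\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{T:main}: the divergent part]
We have
\[
m(n)-m(n-1)\le\kappa+\log_2\frac{\psi(n-1)}{\psi(n)},
\]
and the logarithms on the right have sum at most $2\log_2N$ over $2\le n\le N$. So all but $O(\log N)$ of the positive integers $m\le m(N)$ satisfy $m\le m(n)\le m+\kappa$ for some $n\le N$. Each $n$ serves at most $\kappa+1$ values of $m$, and $m(N)\ge N\log_2a$. By Lemma \ref{L:Pliss}, the set $\{n\colon x\in G_{m(n)}\}$ therefore has lower density at least $c_2$ for almost every $x$. By Lemma \ref{L:bad}, its good elements have lower density at least $c_2/2$. Since $\psi$ is non-increasing, partial summation shows that the sum of $\psi(n)$ over these elements diverges.

Let $\mathbb K_i'=\{n\in\mathbb K_i\colon\psi(n)\le\varphi(n)\}$. For the other $n$ we have $\psi(n)=n^{-2}$, so they do not affect divergence. Put
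\[
Y_i(x)=\sum_{\substack{n\in\mathbb K_i'\\ n\text{ good for }(\beta,x)}}\psi(n)1_{G_{m(n)}}(x),\qquad Z_i(x)=\sum_{n\in\mathbb K_i'}1_{F_n}(x).
\]
We have shown that $\sum Y_i=\infty$ almost surely. By item $(ii)$ of Lemma \ref{L:Levy} and item $(i)$ of Proposition \ref{P:moments},
\begin{equation}\label{E:div}
\sum_i\mathbb E(Z_i\mid\mathcal F_{g_i})=\infty\quad\text{almost surely.}
\end{equation}

Since $\#\mathbb K_i\cdot n_i^{-\sigma}\to0$, item $(ii)$ of Proposition \ref{P:moments} gives $\mathbb E(Z_i^2\mid\mathcal F_{g_i})\ll\mathbb E(Z_i\mid\mathcal F_{g_i})$. By the Cauchy--Schwarz inequality,
\[
\mathbb P(Z_i>0\mid\mathcal F_{g_i})\gg\mathbb E(Z_i\mid\mathcal F_{g_i}).
\]
In view of \eqref{E:div}, for almost every $x$ the sum of these conditional probabilities diverges along some residue class of $i$ modulo $3$. For large $i$ we have $m(n_{i+1})\le g_{i+3}$, so $\{Z_i>0\}\in\mathcal F_{g_{i+3}}$. Item $(i)$ of Lemma \ref{L:Levy}, applied to each residue class, shows that almost surely $Z_i>0$ for infinitely many $i$. Every such $x$ lies in $E_\beta(\{y_n\},\varphi)$.
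\end{proof}

\section{Proofs of Corollary \ref{C:main} and Theorems \ref{T:conv} and \ref{T:EK}}

\subsection{Direct consequences}

\begin{proof}[Proof of Corollary \ref{C:main}]
The set $\mathcal E(\mu)$ lies in a Borel set of dimension zero, which is $\nu$-null. So $(i)$ follows from Fubini's theorem. For $(ii)$, take $s_k\nearrow\hdim X$ and nonzero $s_k$-Frostman measures $\mu_k$ supported in $X$. If $\beta\notin\bigcup_k\mathcal E(\mu_k)$, the set in question has full measure for every $\mu_k$, and so has dimension at least $s_k$ for every $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:EK}]
After an affine change of variable and a normalization, $\mu$ is a probability measure on $[0,1]$. Apply Proposition \ref{P:key} for the pair $(s/2,\delta)$, with $W=J$, $m_j=j$, $\mu_j=\mu$ and $R=2^r$. The resulting sets $\mathcal B_r$ satisfy $\sum_r\nu(\mathcal B_r)<\infty$ for every $\nu\in\mathcal M_\delta$. Thus $\hdim\limsup\mathcal B_r\le\delta$. If $\beta\in(1,b]$ lies outside this set and $|\xi|$ is large, then one of the $J$ factors has modulus at most $(|\xi|/2)^{-\varepsilon}$, and the others have modulus at most $1$. Let $b\to\infty$ through the integers.
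\end{proof}

\subsection{The convergent part}

\begin{proof}[Proof of Theorem \ref{T:conv}]
$(i)$ We may assume that $\mu$ is a probability measure on $[0,1)$. Let $1-s<t<1$ and $1<a<b$, and let $\nu\in\mathcal M_t$ be supported in $[a,b]$. Let $h,n\in\mathbb N$ and $Y\ge1$. The $\beta\in[a,b]$ for which $h\beta^n$ lies in a given unit subinterval of $[Y,2Y]$ form an interval of length $O(1/Y)$. Apply Lemma \ref{L:L2} and sum over the powers of two $Y\ge a^n/2$. Uniformly in $h$, this gives
\[
\int|\widehat\mu(h\beta^n)|^2\,d\nu(\beta)\ll\sum_YY^{1-s-t}\ll a^{-(s+t-1)n}.
\]
By Lemma \ref{L:Fro}, the series $\sum_n\sum_{h\le n^2}|\widehat\mu(h\beta^n)|$ converges for all $\beta>1$ outside a set of dimension at most $1-s$. Lemma \ref{L:ET} gives
\[
\mu\{x\colon\|x\beta^n-y_n\|<\varphi(n)\}\ll\varphi(n)+n^{-2}+\sum_{h=1}^{n^2}|\widehat\mu(h\beta^n)|,
\]
and the Borel--Cantelli lemma proves $(i)$.

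$(ii)$ We use neighbourhoods of lattices, as in the classical examples of projection theory (see \cite{LL}). The following is a special case of \cite[Example 4.6]{Fa}. Let $0<\alpha<\alpha'$, and let $\{n_k\}$ increase sufficiently fast. Suppose that every subinterval of length $2^{-\alpha n_k}$ of a compact interval $I_0$ contains an interval of length $2^{-\alpha'n_k}$ lying in a closed set $X_k$. Then $I_0\cap\bigcap_kX_k$ has dimension at least $\alpha/\alpha'$.

Choose $s<\gamma<1-t$, and then $\varepsilon>0$ with
\[
\frac{\gamma-\varepsilon}{1+3\varepsilon}>s,\qquad\frac{1-\gamma-\varepsilon}{1+3\varepsilon}>t.
\]
Put $Q_k=\lceil2^{\gamma n_k}\rceil$ and
\begin{align*}
X&=\{x\in[0,1]\colon\operatorname{dist}(x,Q_k^{-1}\mathbb Z)\le2^{-(1+2\varepsilon)n_k}\text{ for all }k\},\\
B&=\{\beta\in[2,2^{1+\varepsilon}]\colon\operatorname{dist}(\beta^{n_k},Q_k\mathbb Z)\le2^{-\varepsilon n_k}\text{ for all }k\}.
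\end{align*}
The criterion applies to $X$ with $\alpha=\gamma-\varepsilon$ and $\alpha'=1+3\varepsilon$. For $n\ge2$, the derivative of $\beta^n$ on $[2,2^{1+\varepsilon}]$ lies between $2^n$ and $n2^{(1+\varepsilon)n}$. So the criterion also applies to $B$, with $\alpha=1-\gamma-\varepsilon$ and the same $\alpha'$. Thus $\hdim B>t$, and $X$ supports an $s$-Frostman probability measure $\mu$.

Let $x\in X$ and $\beta\in B$. Write $x=p/Q_k+\eta$ and $\beta^{n_k}=Q_kp'+\eta'$, with integers $0\le p\le Q_k$ and $p'$ and with errors as in the definitions. Then
\[
|x\beta^{n_k}-pp'|\le|\eta'|+|\eta|\beta^{n_k}\le2^{1-\varepsilon n_k}.
\]
Hence $X\subset E_\beta(\{0\},\varphi)$ for every $\beta\in B$, where $\varphi(n)=\min\{1,2^{2-\varepsilon n}\}$.
\end{proof}

\subsection{The exceptional set can be residual}

\begin{proposition}\label{P:res}
There is a Frostman probability measure $\mu$ such that, for a residual set of $\beta\in[20,21]$, the sequence $\{x\beta^n\}_{n\ge1}$ is uniformly distributed modulo one for no $x$ in the support of $\mu$.
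\end{proposition}
\begin{proof}
Let $\{\beta_k\}$ be dense in $[20,21]$. We build a Cantor set $X$, starting from $[0,1]$. At stage $k$ the current intervals have a common length $\ell$. Let $N_k$ be the least integer with $\beta_k^{-N_k}\le\ell/4$. For $n=N_k,\dots,kN_k$ in turn, replace each current interval by two components of $\{x\colon\|x\beta_k^n\|\le1/8\}$ contained in it. This is possible because the current length is always at least $4\beta_k^{-n}$. The contraction ratios are bounded below, so the measure on $X$ which splits mass equally at every step is Frostman.

For $\beta$ in an open neighbourhood of $\beta_k$, we have $\|x\beta^n\|<1/7$ for all $x\in X$ and $N_k\le n\le kN_k$. The bases lying in infinitely many of these neighbourhoods form a residual subset of $[20,21]$. For such a base and any $x\in X$, the set of $n$ with $\|x\beta^n\|<1/7$ has upper density one.
\end{proof}

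\end{document}
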